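\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}

\renewcommand\P{{\mathbf P}}
\newcommand\E{{\mathbf E}}
\newcommand\R{{\mathbf R}}
\newcommand\CC{{\mathcal C}}
\newcommand\CE{{\mathcal E}}
\newcommand\Bx{{\mathbf x}}
\newcommand\By{{\mathbf y}}
\newcommand\Bz{{\mathbf z}}
\newcommand\ep{\varepsilon}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\cost{\operatorname{cost}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{question}[subsection]{Question}
\newtheorem{conjecture}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\begin{document}

\title{Shrinkage of threshold formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

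\begin{abstract}
We determine, up to a factor $n^{o(1)}$, the size of threshold formulas that approximate the parity function $\chi_n$ at every constant depth. If $F$ has $L$ leaves, arbitrary real weights and depth $o(\log n/\log\log n)$, then
$$|\E_{\Bx\in\{-1,1\}^n}F(\Bx)\chi_n(\Bx)|\le L\,n^{-3/2+o(1)}.$$
The exponent $3/2$ is attained at depth two. The previous lower bound for depth $d$, even for exact computation, was $n^{1+\Theta(1/d)}$. In the same range of depths we show that Andreev's function needs $n^{5/2-o(1)}$ leaves. Both results come from a structure theorem for threshold formulas on random subcubes.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Let $\CC_n=\{-1,1\}^n$. A \emph{threshold gate} computes $\sgn(w_0+w_1y_1+\dots+w_fy_f)$ on $\CC_f$. The weights are real numbers, and we always choose them so that the sum does not vanish on $\CC_f$. A \emph{threshold formula} is a rooted tree with variables at the leaves and threshold gates, of any fan-in, at the other nodes. Its \emph{size} is the number of leaves, and its \emph{depth} is the largest number of gates on a path from the root. Negations and constants are absorbed into the weights. A formula has at least as many wires as leaves, so our lower bounds also hold for wires.

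The standard test case for this model is the parity function $\chi_n(\Bx)=x_1\cdots x_n$. For threshold \emph{circuits}, where a gate may feed many others, depth helps a great deal. Paturi and Saks \cite{PS} computed parity in depth $d$ with $n^{1+\exp(-\Omega(d))}$ wires. Impagliazzo, Paturi and Saks \cite{IPS} proved a lower bound of the same shape, and Chen, Santhanam and Srinivasan \cite{CSS} extended it to approximate computation. The construction of \cite{PS} reuses each gate many times, which suggests the following.

\begin{question}\label{question:exact}
Can threshold formulas of depth $d$ compute parity in size $n^{1+\delta_d}$, with $\delta_d\to0$ as $d\to\infty$?
\end{question}

The best lower bound known to us is the recent result of Zhou and Li \cite{ZL}, who showed that $n^{1+26/(39d-40)-o(1)}$ wires are needed. This leaves Question \ref{question:exact} open. The classical theory of shrinkage \cite{Su,Ha} does not answer it either: it has been extended to every finite unate basis by Chockler and Zwick \cite{CZ}, but the exponent obtained there depends on the fan-in.

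At depth two the cost of \emph{approximating} parity is understood. Kane and Williams \cite{KW} showed that $\Theta(n^{3/2})$ wires are necessary and sufficient for agreement on $99\%$ of the inputs. So one can ask a sharper question.

\begin{question}\label{question:approx}
What is the size of the smallest threshold formula of depth $d$ that approximates parity?
\end{question}

We answer both questions. For $N\ge16$ and $d\ge1$ put
$$\Lambda_d(N):=\exp\big(\sqrt{d\log N\log\log N}\big).$$
This is $N^{o(1)}$ whenever $d=o(\log N/\log\log N)$. All implied constants in the paper are absolute.

\begin{theorem}[Main application]\label{theorem:parity}
Let $n\ge16$, and let $F$ be a threshold formula on $n$ variables of size $L$ and depth at most $d$. Then
$$|\E_{\Bx\in\CC_n}F(\Bx)\chi_n(\Bx)|\le\Lambda_d(n)^{O(1)}\frac{L}{n^{3/2}}.$$
\end{theorem}

Example \ref{example:layers} shows that depth two attains this bound, up to the first factor, throughout the range $2n\le L\le n^{3/2}$. Thus the answer to Question \ref{question:approx} is $n^{3/2+o(1)}$ for every constant $d\ge2$, and the answer to Question \ref{question:exact} is no. The bound improves on \cite{ZL} for every $d\ge3$.

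We do not determine the exponent for exact computation, which lies between $3/2$ and $2$. At depth two, exponents larger than $3/2$ are known for that problem through bounds on slicing the hypercube (see \cite{YY,SX}), and we do not improve those.

The method has three further consequences.

First, it gives the optimal exponent for the average sensitivity, that is, for the expected number of coordinates of a random $\Bx$ whose flip changes $F(\Bx)$. We write $\widehat F(S)$ for the Fourier coefficients of $F$.

\begin{theorem}\label{theorem:fourier}
Let $F$ be a threshold formula of size $L\ge16$ and depth at most $d$. Then for every integer $t\ge1$,
$$\sum_{|S|\ge t}\widehat F(S)^2\le\Lambda_d(L)^{O(1)}\frac{L}{t^{3/2}}.$$
Consequently the average sensitivity of $F$ is at most $\Lambda_d(L)^{O(1)}L^{2/3}$.
\end{theorem}

Second, we obtain a super-quadratic lower bound for an explicit function. Let $n=2^k$ and $m=\lfloor n/k\rfloor$. Andreev's function $A_n(\Bz,\By)$ \cite{An} reads the truth table $\Bz$ of a function $\CC_k\to\{-1,1\}$, together with $k$ blocks $\By_1,\dots,\By_k\in\CC_m$. It returns the entry of $\Bz$ at the point $(\chi_m(\By_1),\dots,\chi_m(\By_k))$. It has at most $2n$ variables.

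\begin{theorem}\label{theorem:andreev}
For $n=2^k\ge16$, every threshold formula of depth at most $d$ that computes $A_n$ has size at least $n^{5/2}\Lambda_d(n)^{-O(1)}$.
\end{theorem}

The exponent $5/2$ was obtained in \cite{KW} for circuits of depth two and, with a related function, for a majority vote of such circuits. Nechiporuk's method \cite{Ne} applies at all depths but cannot exceed $n^2$. We know of no earlier super-quadratic bound for a function in $\mathsf P$ against threshold formulas of depth three or more with arbitrary weights.

Third, consider a circuit of depth $d$ with $W$ wires in which every gate has fan-out at most $\phi$. It unfolds into a formula of size at most $\phi^{d-1}W$. Hence all three theorems extend to constant-depth circuits whose gates have fan-out $n^{o(1)}$, with no restriction on the fan-out of the variables.

\section{Structure of formulas on random subcubes}\label{section:structure}

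For $\Bx\in\CC_n$ and $I\subset[n]$, let $Q(\Bx,I)$ be the subcube of points that agree with $\Bx$ outside $I$. The coordinates in $I$ are its \emph{free} coordinates. We take $\Bx$ to be uniform, and we take $I$ to contain each index independently with probability $p$, independently of $\Bx$.

\begin{question}\label{question:shrink}
What does a threshold formula of size $L$ look like on $Q(\Bx,I)$?
\end{question}

Two examples indicate what to expect.

\begin{example}[One gate]\label{example:majority}
Let $F$ be the majority of $L$ variables, and let $pL$ be large. With probability of order $\sqrt p$, the sum of the fixed coordinates is $O(\sqrt{pL})$, and then all of the roughly $pL$ free coordinates matter. When the sum is much larger, $F$ is nearly constant on the subcube. So about $p^{3/2}L$ coordinates matter on average.
\end{example}

\begin{example}[Cancellation among the inputs]\label{example:layers}
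Let $s(\Bx)$ be the number of negative coordinates of $\Bx$, and let $J$ consist of $t$ integers nearest to $n/2$. Put $F=\chi_n$ when $s\in J$. Elsewhere let $F$ be a constant $\theta=\pm1$, chosen so that $\theta\,\E[\chi_n\mathbf 1_{s\notin J}]\ge0$. As a function of $s$, $F$ has at most $t+1$ jumps. It is therefore an affine combination of at most $t+1$ gates $\sgn(s-j-1/2)$, and has a formula of depth two and size at most $(t+1)n$. Moreover
$$\E F\chi_n\ge\P(s\in J).$$
The right side is $\Omega(t/\sqrt n)$ for $t\le\sqrt n$. It exceeds $0.99$ for $t=\lceil3\sqrt n\rceil$ and large $n$, and in that case the average sensitivity is $\Omega(n)=\Omega(L^{2/3})$.
\end{example}

In Example \ref{example:layers} the weighted sum at the top gate always equals $\pm1$, although the gate has many inputs. Thus the fan-in of a gate above the bottom layer says nothing about its anti-concentration. We will show that such cancellation is paid for by the leaves below the gate, at the rate seen in Example \ref{example:majority}.

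\begin{definition}\label{definition:decomposition}
A function on a subcube is \emph{simple} if it is constant, or equals $\pm y_i$ for one free coordinate $i$. A \emph{decomposition} of $F:\CC_n\to\{-1,1\}$ assigns to every subcube $Q$ a partition of $Q$ into subcubes, called \emph{cells}, and a function $F_Q:Q\to\{-1,1\}$ that is simple on each cell.

Its \emph{error} is the maximum, over all $Q$, of the fraction of points of $Q$ at which $F_Q\ne F$. The \emph{exceptional set} $W(\Bx,I)$ consists of those $i\in I$ that are fixed in the cell of $Q(\Bx,I)$ containing $\Bx$. The \emph{cost} at density $p$ is
$$\cost(p):=\E|W(\Bx,I)|.$$
\end{definition}

\begin{theorem}[Structure of threshold formulas, main result]\label{theorem:main}
Let $F$ be a threshold formula on $n$ variables of size $L$ and depth at most $d$, and let $N\ge\max(n,L,16)$. Then $F$ has a decomposition of error at most $N^{-8}$ such that
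$$\cost(p)\le\Lambda_d(N)^{O(1)}p^{3/2}L\qquad\text{for all }1/N\le p\le1.$$
\end{theorem}

If $Q(\Bx,I)$ has more than one cell, then $W(\Bx,I)$ is non-empty. Hence
\begin{equation}\label{eqn:onecell}
\P\big(Q(\Bx,I)\text{ has more than one cell}\big)\le\cost(p).
\end{equation}

One step of the proof has a parallel in the work of Aaronson and Nguyen \cite{AN} on linear maps that nearly preserve the hypercube. They set aside a small exceptional set of columns, outside of which each row (after a low-rank correction) is zero or has a single entry $\pm1$. Littlewood--Offord estimates keep that set small. Our decomposition is similar, with the inputs of a gate in the role of the rows, but we use none of their theorems. Outside the exceptional set every input is simple. The weighted sum at the gate is then affine, and a Littlewood--Offord estimate limits the new exceptional coordinates that the gate creates.

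Several other ingredients have precedents. The exponent $3/2$ for a single gate appears in \cite{KW}. Fixing a few further variables after a random restriction, and tolerating a small error, are used for threshold circuits in \cite{CSS,HHTT}. Examining the variables of a gate in decreasing order of weight is a standard device, see \cite{Se}.

The new step is Lemma \ref{lemma:smallball}. A layer-by-layer argument spends part of the restriction on each layer, so its exponent decays with the depth. We use the same restriction for every layer. Restrictions with more free coordinates enter only in the analysis, where they give a recursive bound on the probability that a gate is close to its threshold.

We will need the following form of the Littlewood--Offord inequality.

\begin{theorem}[Erd\H os \cite{Er}]\label{theorem:erdos}
Let $\beta_1,\dots,\beta_r$ be real numbers of absolute value at least $b>0$, and let $\xi_1,\dots,\xi_r$ be independent uniform signs. Then $\sum_j\beta_j\xi_j$ lies in any given half-open interval of length $2b$ with probability at most $2^{-r}\binom r{\lfloor r/2\rfloor}\le r^{-1/2}$.
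\end{theorem}

We also use Hoeffding's inequality $\P(\sum_j\beta_j\xi_j>a\|\beta\|_2)\le e^{-a^2/2}$, for $a\ge0$. For a binomial variable $X$ of mean $\mu$ we use the standard bounds $\P(X\le\mu/2)\le e^{-\mu/8}$ and $\P(X\ge r)\le(e\mu/r)^r$.

{\bf Notation.} Logarithms are natural. The point $\Bx^{(i)}$ is $\Bx$ with its $i$-th coordinate flipped. For $0<\ep\le1/4$ we set
\begin{equation}\label{eqn:parameters}
\gamma:=\tfrac12-\ep,\qquad\lambda:=10\log N,\qquad K:=(20000\lambda)^{1/(2\ep)}.
\end{equation}
Since $N\ge16$, we have $K\ge\lambda\ge27$.

Section \ref{section:gate} contains the key lemmas, and Section \ref{section:general} proves Theorem \ref{theorem:main}. The applications follow in Sections \ref{section:application:1} and \ref{section:application:2}, and Section \ref{section:problem} lists some open problems.

\section{Structural relation between a gate and its inputs}\label{section:gate}

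Throughout this section $F$ has size $L$, and $N\ge\max(n,L,16)$. We write $F=\sgn G$, where
$$G=w_0+w_1F_1+\dots+w_fF_f$$
and $F_1,\dots,F_f$ are the subformulas feeding the top gate. We assume that the $F_t$ have decompositions with the following properties, for some $B\ge L$.

\begin{enumerate}[(i)]
\item Their errors sum to at most $N^{-8}$.
\item Their costs sum to at most $Bp^{1+\gamma}$, for every $1/N\le p\le1$.
\end{enumerate}

For each subcube $Q$, take the common refinement of the $f$ partitions. Its parts are subcubes, which we call \emph{input cells}. Let $R$ be the input cell of $Q=Q(\Bx,I)$ containing $\Bx$, and let $W'\subset I$ be the set of coordinates fixed in $R$. Then $W'$ is the union of the $f$ exceptional sets, so
\begin{equation}\label{eqn:inputcost}
\E|W'|\le Bp^{1+\gamma}.
\end{equation}
For fixed $I$ the input cells partition $\CC_n$. Thus, given $I$ and $R$, the point $\Bx$ is uniform in $R$.

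Define $\widetilde G:=w_0+\sum_tw_t(F_t)_Q$ on $Q$. By our convention on weights, neither $G$ nor $\widetilde G$ vanishes anywhere. Each $(F_t)_Q$ is simple on $R$, so for $\By\in R$ we can write
\begin{equation}\label{eqn:affine}
\widetilde G(\By)=a+\sum_{j=1}^m\beta_jy_{i_j},\qquad|\beta_1|\ge\dots\ge|\beta_m|>0.
\end{equation}
Here $i_1,\dots,i_m$ are distinct free coordinates of $R$, and ties are broken by index. Put $b_j:=|\beta_j|$ for $j\le m$ and $b_j:=0$ for $j>m$. These data depend only on $I$ and $R$. For an integer $s\ge1$ and a real $u\ge1$, consider the event
$$\CE(s,u):=\big\{|\widetilde G(\Bx)|\le u\,b_s\big\}.$$

We compare this event with a quantity that does not depend on $I$ or $p$. Let
$$S_u(\Bx):=\Big\{i\in[n]:|G(\Bx)|\le\frac u2\,|G(\Bx)-G(\Bx^{(i)})|\Big\},\qquad H_u(\Bx):=|S_u(\Bx)|.$$
As $G$ never vanishes and depends on at most $L$ variables, $H_u\le L$. Given $\Bx$, the number $|I\cap S_u(\Bx)|$ is binomial with parameters $H_u(\Bx)$ and $p$.

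Call $(\Bx,I)$ \emph{clean} if $\widetilde G=G$ at $\Bx$ and at every $\Bx^{(i)}$ with $i\in I$. Given $Q$, each of these points is uniform in $Q$. So by (i),
\begin{equation}\label{eqn:clean}
\P\big((\Bx,I)\text{ is not clean}\big)\le(n+1)N^{-8}\le N^{-6}.
\end{equation}

\begin{claim}\label{claim:dictionary}
If $(\Bx,I)$ is clean, then $\CE(s,u)$ holds if and only if $|(I\setminus W')\cap S_u(\Bx)|\ge s$.
\end{claim}

\begin{proof}(of Claim \ref{claim:dictionary})
For $i\in I\setminus W'$, both $\Bx$ and $\Bx^{(i)}$ lie in $R$. Hence $\frac12|G(\Bx)-G(\Bx^{(i)})|$ is the absolute value of the coefficient of $y_i$ in \eqref{eqn:affine}. Also $G(\Bx)=\widetilde G(\Bx)\ne0$. So both conditions say that at least $s$ coefficients have absolute value at least $|\widetilde G(\Bx)|/u$.
\end{proof}

Our first lemma is a relative form of Theorem \ref{theorem:erdos}. It compares a narrow window around the threshold with a wider one.

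\begin{lemma}[Anti-concentration I]\label{lemma:cell}
Let $r\ge1$ be an integer, let $1\le u\le\sqrt r$, and put $v:=4\sqrt{\lambda r}$. Then
$$\P\big(\CE(2r,u)\big)\le\frac{3u}{\sqrt r}\,\P\big(\CE(r,v)\big)+2N^{-10}.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:cell})
Condition on $I$ and $R$. If $b_{2r}=0$, then $\CE(2r,u)$ is impossible. Otherwise condition further on all coordinates of $\Bx$ except $i_{r+1},\dots,i_{2r}$. Then
$$\widetilde G(\Bx)=a'+X,\qquad X=\sum_{r<j\le2r}\beta_jx_{i_j},$$
where $a'$ is fixed and $X$ has variance at most $rb_r^2$. It suffices to prove the inequality under this conditioning.

Suppose that $|a'|>2\sqrt{\lambda r}\,b_r$. Then $\CE(2r,u)$ forces
$$|X|>(2\sqrt{\lambda r}-\sqrt r)\,b_r\ge\sqrt{2\lambda r}\,b_r.$$
By Hoeffding's inequality this has probability at most $2e^{-\lambda}=2N^{-10}$.

Suppose instead that $|a'|\le2\sqrt{\lambda r}\,b_r$. By Chebyshev's inequality, $|X|\le2\sqrt r\,b_r$ with probability at least $3/4$, and in that case $\CE(r,v)$ holds. On the other hand, $[-ub_{2r},ub_{2r}]$ is covered by $\lfloor u\rfloor+1\le2u$ half-open intervals of length $2b_{2r}$. By Theorem \ref{theorem:erdos}, the probability of $\CE(2r,u)$ is at most $2u/\sqrt r\le\frac34\cdot3u/\sqrt r$.
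\end{proof}

We now apply Lemma \ref{lemma:cell} at every density. If $\Bx$ is close to the threshold, then either the exceptional set is large or we may pass to a wider window. The first alternative is paid for by \eqref{eqn:inputcost}, and the second gains a factor of order $K$.

\begin{lemma}[Anti-concentration II]\label{lemma:smallball}
For all real $u\ge1$ and $h>0$,
$$\P_{\Bx\in\CC_n}\big(H_u(\Bx)\ge h\big)\le34KB\,\frac{u^{2\gamma}}{h^{1+\gamma}}.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:smallball})
Let $\Theta$ be the supremum of $\P(H_u\ge h)\,h^{1+\gamma}u^{-2\gamma}$ over $u\ge1$ and $h>0$. Only $h\le L$ contributes, so $\Theta$ is finite. Fix $u\ge1$ and $0<h\le L$, and put
$$r:=\lceil K^2u^2\rceil\le2K^2u^2.$$
If $h\le8r$, then
\begin{equation}\label{eqn:easy}
\P(H_u\ge h)\,h^{1+\gamma}u^{-2\gamma}\le L(16K^2)^\gamma\le4KB.
\end{equation}

Assume now that $h>8r$. We sample $I$ at density $p:=8r/h$, which lies in $[1/N,1]$. Since $r\ge\lambda$, both $e^{-r}$ and $2^{-r}$ are at most $N^{-6}$.

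{\bf Step 1.} If $H_u(\Bx)\ge h$, then $|I\cap S_u(\Bx)|$ has mean at least $8r$. So it is at least $4r$, except with probability $e^{-r}$. By \eqref{eqn:inputcost} and Markov's inequality,
$$\P(|W'|>2r)\le\frac{Bp^{1+\gamma}}{2r}=\frac{4Bp^\gamma}{h}.$$
If $|I\cap S_u(\Bx)|\ge4r$, $|W'|\le2r$ and $(\Bx,I)$ is clean, then $\CE(2r,u)$ holds by Claim \ref{claim:dictionary}. Together with \eqref{eqn:clean}, this gives
\begin{equation}\label{eqn:step1}
\P(H_u\ge h)\le\P\big(\CE(2r,u)\big)+\frac{4Bp^\gamma}{h}+2N^{-6}.
\end{equation}

{\bf Step 2.} Let $v:=4\sqrt{\lambda r}$. If $\CE(r,v)$ holds and $(\Bx,I)$ is clean, then $|I\cap S_v(\Bx)|\ge r$ by Claim \ref{claim:dictionary}. When $H_v(\Bx)<h/64$, this binomial variable has mean less than $r/8$. It then reaches $r$ with probability at most $(e/8)^r\le2^{-r}$. Hence
\begin{equation}\label{eqn:step2}
\P\big(\CE(r,v)\big)\le\P(H_v\ge h/64)+2N^{-6}.
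\end{equation}

{\bf Step 3.} We have $3u/\sqrt r\le3/K\le1$. Combining \eqref{eqn:step1}, Lemma \ref{lemma:cell} and \eqref{eqn:step2}, we obtain the recursion
\begin{equation}\label{eqn:recursion}
\P(H_u\ge h)\le\frac3K\,\P(H_v\ge h/64)+\frac{4Bp^\gamma}{h}+5N^{-6}.
\end{equation}
Multiply both sides by $h^{1+\gamma}u^{-2\gamma}$. Since $v\le6\sqrt\lambda\,Ku$ and $\gamma\le1/2$, the first term becomes at most
$$\frac3K\cdot\Theta\cdot6\sqrt\lambda\,K^{2\gamma}\cdot64^{3/2}=9216\sqrt\lambda\,K^{-2\ep}\,\Theta\le\frac\Theta2,$$
by the choice of $K$ in \eqref{eqn:parameters}. Since $p\le16K^2u^2/h$, the second term becomes at most $16KB$. The third becomes at most $5N^{-6}N^{3/2}\le KB$.

In view of \eqref{eqn:easy}, it follows that $\Theta\le\Theta/2+17KB$. Thus $\Theta\le34KB$.
\end{proof}

We next return to a single density $p$, which is unrelated to the densities used in the last proof.

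\begin{lemma}[Anti-concentration III]\label{lemma:tail}
Let $1/N\le p\le1$, let $s\ge2$ be an integer, and put $\tau_s:=(\sum_{j\ge s}b_j^2)^{1/2}$. Then
$$\P\big(|\widetilde G(\Bx)|\le2\sqrt\lambda\,\tau_s\big)\le\frac{1088\,\lambda KB\,p^{1+\gamma}}{s}+N^{-6}.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:tail})
Let $t$ range over those of the numbers $s,2s,4s,\dots$ that are at most $n$. There are at most $\lambda$ of them, and $\tau_s^2\le\sum_ttb_t^2$. So the event in the lemma implies $\CE(t,2\lambda\sqrt t)$ for some such $t$.

Fix $t$ and put $u:=2\lambda\sqrt t$. If $\CE(t,u)$ holds and $(\Bx,I)$ is clean, then $X:=|I\cap S_u(\Bx)|\ge t$ by Claim \ref{claim:dictionary}. As $t\ge2$,
$$\P(X\ge t\mid\Bx)\le\min\Big(1,\frac{\E[X(X-1)\mid\Bx]}{t(t-1)}\Big)\le2\min\big(1,(pH_u(\Bx)/t)^2\big).$$
Averaging over $\Bx$ and applying Lemma \ref{lemma:smallball},
\begin{align*}
\P(X\ge t)&\le4\,(p/t)^2\int_0^{t/p}h\,\P(H_u\ge h)\,dh\\
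&\le\frac4{1-\gamma}\cdot34KB\,u^{2\gamma}(p/t)^{1+\gamma}\le\frac{544\,\lambda KB\,p^{1+\gamma}}{t}.
\end{align*}
In the last step we used $\gamma\le1/2$ and $u^{2\gamma}\le2\lambda t^\gamma$. Now sum over $t$ and add the probability in \eqref{eqn:clean}.
\end{proof}

\section{Treatment for general formulas: proof of Theorem \ref{theorem:main}}\label{section:general}

We first prove a version in which the parameter $\ep$ is left free.

\begin{proposition}\label{prop:induction}
Let $\gamma,\lambda,K$ be as in \eqref{eqn:parameters}, and put $\Delta:=400\lambda^2K$. Let $F$ be a threshold formula on $n\le N$ variables, of size $L\le N$ and depth at most $d$, with $g\le N^2$ gates. Then $F$ has a decomposition of error at most $gN^{-10}$ such that
$$\cost(p)\le\Delta^dL\,p^{1+\gamma}\qquad\text{for all }1/N\le p\le1.$$
\end{proposition}

\begin{proof}(of Proposition \ref{prop:induction})
We induct on $d$. A single variable is simple on every subcube, so it has a decomposition with no error and no cost.

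Otherwise write $F=\sgn G$ as in Section \ref{section:gate}, and decompose the inputs $F_t$ by induction. Their errors sum to at most $(g-1)N^{-10}$. Their sizes sum to $L$; this is where we use that $F$ is a formula. So assumptions (i) and (ii) of Section \ref{section:gate} hold with $B:=\Delta^{d-1}L$.

{\bf Construction.} We subdivide each input cell $R$, using the representation \eqref{eqn:affine}. For $\By\in R$ and $0\le j\le m$, put
$$a_j(\By):=a+\sum_{l\le j}\beta_ly_{i_l}.$$
Let $q(\By)$ be the least $j\ge0$ for which
\begin{equation}\label{eqn:stop}
\min\big(|a_j(\By)+b_{j+1}|,\,|a_j(\By)-b_{j+1}|\big)>\sqrt{2\lambda}\,\tau_{j+2}.
\end{equation}
At $j=\max(m-1,0)$ the right side is zero, while $a_j\pm b_{j+1}$ are values of $\widetilde G$ and hence non-zero. So $q\le\max(m-1,0)$.

Whether $q(\By)=j$ depends only on $y_{i_1},\dots,y_{i_j}$. Therefore, by fixing the coordinates $i_1,\dots,i_{q(\By)}$ of each $\By$, we partition $R$ into subcubes. These are the cells for $F$. On a cell with $q=j$ we set
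$$F_Q(\By):=\sgn(a_j+\beta_{j+1}y_{i_{j+1}}),$$
read as $\sgn a$ when $m=0$. This function is simple.

{\bf Error.} On a cell with $q=j$, condition on $y_{i_{j+1}}$. By \eqref{eqn:stop} and Hoeffding's inequality, the remaining terms of \eqref{eqn:affine} change the sign with probability at most $e^{-\lambda}=N^{-10}$. Also $\sgn\widetilde G=F$ wherever all the $(F_t)_Q$ are correct. The error is thus at most $gN^{-10}$.

{\bf Cost.} The new exceptional set has size $|W'|+q(\Bx)$. Let $2\le s\le n$, and condition on $I$, $R$ and the first $s-2$ of the coordinates $x_{i_j}$. These determine whether $q(\Bx)\ge s-1$. If it is so, then $m\ge s$ and \eqref{eqn:stop} fails at $j=s-2$. Hence with probability at least $1/2$ over $x_{i_{s-1}}$ we have $|a_{s-1}(\Bx)|\le\sqrt{2\lambda}\,\tau_s$. Independently, by Chebyshev's inequality, $|\sum_{j\ge s}\beta_jx_{i_j}|\le2\tau_s$ with probability at least $3/4$. Since $\sqrt{2\lambda}+2\le2\sqrt\lambda$, we conclude that
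$$\P(q(\Bx)\ge s-1)\le3\,\P\big(|\widetilde G(\Bx)|\le2\sqrt\lambda\,\tau_s\big).$$
We sum this over $s$, using Lemma \ref{lemma:tail} and $\sum_{s=2}^n1/s\le\lambda/10$. This gives
$$\E\,q(\Bx)\le327\lambda^2KB\,p^{1+\gamma}+3N^{-5}.$$
Finally $3N^{-5}\le N^{-3/2}\le Bp^{1+\gamma}$. Together with \eqref{eqn:inputcost}, we obtain
$$\cost(p)\le(327\lambda^2K+2)Bp^{1+\gamma}\le\Delta^dL\,p^{1+\gamma}.\qedhere$$
\end{proof}

\begin{proof}(of Theorem \ref{theorem:main})
Put $\ep:=\sqrt{d\log\log N/\log N}$, so that $N^\ep=\Lambda_d(N)$.

If $\ep>1/4$, partition each subcube by fixing all of its free coordinates that occur in $F$. There is no error, and the cost is at most $pL\le\sqrt N\,p^{3/2}L\le\Lambda_d(N)^2p^{3/2}L$.

If $\ep\le1/4$, then $d\le N$. Every gate lies above a leaf, so $F$ has at most $dL\le N^2$ gates. Proposition \ref{prop:induction} gives a decomposition of error at most $N^{-8}$. We have $p^{1+\gamma}\le N^\ep p^{3/2}$ for $p\ge1/N$, and
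$$\log\Delta^d=O(d\log\log N/\ep)=O(\log\Lambda_d(N)).$$
The bound on the cost follows.
\end{proof}

\section{Application: Fourier tails and Andreev's function}\label{section:application:1}

From now on we use freely that constants, $\log N$ and $d$ are all at most $\Lambda_d(N)^{O(1)}$ when $d\le\log N$. For larger $d$ we have $\Lambda_d(N)\ge N$, and the theorems of Section \ref{section:intro} are trivial.

\begin{proof}(of Theorem \ref{theorem:fourier})
After deleting unused variables we have $n\le L$. We may assume that $2\le t\le n$. Apply Theorem \ref{theorem:main} with $N=L$ and $p=2/t$.

Let $\omega(Q)$ be the total Fourier weight of $F|_Q$ on sets of size at least two. The standard formula for random restrictions (see \cite[Section 4.3]{OD}) gives
$$\E\,\omega(Q(\Bx,I))=\sum_S\widehat F(S)^2\,\P(|S\cap I|\ge2)\ge\frac12\sum_{|S|\ge t}\widehat F(S)^2,$$
because a binomial variable with mean $2$ has median $2$. We always have $\omega(Q)\le1$. If $Q$ is a single cell, then $F_Q$ has degree at most one, so $\omega(Q)\le\E_Q(F-F_Q)^2\le4N^{-8}$. By \eqref{eqn:onecell},
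$$\sum_{|S|\ge t}\widehat F(S)^2\le2\cost(2/t)+8N^{-8}\le\Lambda_d(L)^{O(1)}Lt^{-3/2}.$$
The average sensitivity equals $\sum_{t\ge1}\sum_{|S|\ge t}\widehat F(S)^2$. The second assertion follows because $\sum_{t\ge1}\min(1,Mt^{-3/2})=O(M^{2/3})$ for $M\ge1$.
\end{proof}

The next proof follows Andreev's argument \cite{An}, as adapted to threshold gates in \cite{KW}. Theorem \ref{theorem:main} does not bound the size of the restricted formula directly, so we apply it to every subformula.

\begin{proof}(of Theorem \ref{theorem:andreev})
Suppose that $A_n$ has a formula of size $L$ and depth at most $d$. We may assume that $n$ is large, $d\le\log n$ and $L\le n^3$. Put $N:=n^3$ and $p:=\log(10k)/m$, where $m=\lfloor n/k\rfloor$.

Fix any truth table $\Bz$ and substitute it into the formula. Apply Theorem \ref{theorem:main} to the subformula at each gate, as a function of the remaining variables $\By$. Sample $Q=Q(\By,I)$ at density $p$. Call a gate \emph{idle} if $Q$ is a single cell in its decomposition.

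The sizes of all these subformulas sum to at most $dL$. By \eqref{eqn:onecell} and Markov's inequality, there is a positive integer
\begin{equation}\label{eqn:gates}
s\le1+\Lambda_d(n)^{O(1)}p^{3/2}L,
\end{equation}
independent of $\Bz$, such that with probability at least $1/2$ all but at most $s$ gates are idle.

With probability at least $1-ke^{-pm}=9/10$, the set $I$ meets every block. Let $I'$ consist of the first element of $I$ in each block that it meets, and put $Q':=Q(\By,I')$. Given $Q$, flipping any fixed subset of $I'$ in $\By$ gives a uniform point of $Q$. Hence, with probability at least $1-dLnN^{-8}\ge9/10$, every gate agrees with its approximating function on all of $Q'$.

Fix an outcome with all three properties. On $Q'$, each idle gate is a constant or a signed variable, and can be absorbed into the weights of its parent. The function computed on $Q'$ is $\Bz$, up to changes of sign of the $k$ variables. We conclude that every function $\CC_k\to\{-1,1\}$ is computed by a tree of at most $s$ threshold gates, each of which reads its children and the $k$ variables.

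There are at most $4^s$ ordered rooted trees with at most $s$ nodes. Consider a gate with $f$ children whose functions have been chosen. Its own function is determined by a region of an arrangement of $2^k=n$ hyperplanes in the weight space $\R^{k+f+1}$. This leaves at most $(n+1)^{k+f+1}$ choices. The numbers $f$ sum to less than $s$, so
$$2^n\le4^s(n+1)^{(k+2)s}.$$
Thus $s=\Omega(n/k^2)$. Since $p=O(k\log k/n)$, the theorem follows from \eqref{eqn:gates}.
\end{proof}

\section{Application: proof of Theorem \ref{theorem:parity}}\label{section:application:2}

\begin{proof}(of Theorem \ref{theorem:parity})
We may assume that $L\le n^{3/2}$. Apply Theorem \ref{theorem:main} with $N=n^2$ and $p=4\log n/n$. For this density,
$$\P(|I|\le1)\le(1+np)\,e^{-p(n-1)}\le n^{-2}.$$

Suppose that $|I|\ge2$ and that $Q=Q(\Bx,I)$ is a single cell. Then $F_Q$ does not depend on some free coordinate of $Q$, so $\E_QF_Q\chi_n=0$. It follows that $|\E_QF\chi_n|\le2N^{-8}$. On all other subcubes we use $|\E_QF\chi_n|\le1$.

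A uniform point of $Q(\Bx,I)$ is uniform in $\CC_n$. Averaging over $Q$ and using \eqref{eqn:onecell}, we obtain
$$|\E F\chi_n|\le\cost(p)+n^{-2}+2N^{-8}\le\Lambda_d(n)^{O(1)}\frac L{n^{3/2}}.\qedhere$$
\end{proof}

\section{Open problems}\label{section:problem}

The first problem concerns exact computation. Example \ref{example:layers}, with $J$ containing every layer, computes parity in size $O(n^2)$. Is $n^{2-o(1)}$ necessary at every constant depth? By the same example, an argument that tolerates a small error under the uniform distribution cannot go beyond the exponent $3/2$.

A second problem is to replace $\Lambda_d(N)^{O(1)}$ in Theorem \ref{theorem:main} by $(\log N)^{O(d)}$. The extra loss arises only in the recursion \eqref{eqn:recursion}.

The problem we find most interesting is to remove the restriction on the depth. Our argument loses a power of $\log N$ at each layer, and so it gives nothing for deep formulas of small fan-in. There the method of \cite{Su,CZ} applies instead, and it seems plausible that the two can be combined.

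\begin{conjecture}
There is an absolute constant $c>0$ such that every threshold formula of size $L$, of any depth, has average sensitivity $O(L^{1-c})$.
\end{conjecture}

\end{document}
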